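\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\md}{mdeg}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Restriction of sections of proper morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
\subsection{}
Let $\pi:X\to B$ be a proper morphism of complex varieties. For a subvariety $Y$ of $B$, a \emph{pseudosection over $Y$} is an irreducible closed subvariety $Z\subset X$ such that $\pi(Z)=Y$ and the general fibre of $Z\to Y$ is rationally connected. The image of a section over $Y$ is an example. By \cite{ghs}, a pseudosection over $B$ contains sections over a general curve in $B$. Our main result is that over a very general complete intersection of large degree there are no other sections.

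\begin{thm}\label{thm:main}
For each $n\geq 2$ there is a constant $c_n>0$ with the following property. Let $B\subset\P^M$ be an irreducible quasi-projective variety of dimension $n$, and let $d$ be larger than a bound depending only on $B\subset \P^M$. Let $\pi:X\to B$ be a proper morphism whose generic fibre has dimension at most $c_nd^n\deg B$. If $1\leq k\leq n-1$ and $Y$ is the intersection of $B$ with $k$ very general hypersurfaces of degree $d$, then every pseudosection over $Y$, and in particular every section over $Y$, is contained in a pseudosection over $B$.
\end{thm}

The case $k=n-1$ answers a question of Graber, Harris, Mazur and Starr \cite[Question 7.1]{ghms}, in the form conjectured by Graber and Starr \cite[Conjecture 1.2]{gs}; see also \cite[Question 1.13]{qu1}.

The main theorem of \cite{ghms} deduces from a section over a suitable very general curve that \emph{some} pseudosection exists, but it does not locate the given section. The extension of a given section was proved for abelian schemes by Fakhruddin \cite{fak}, when $B$ is smooth and has a compactification with boundary of codimension at least two, and for families of abelian varieties over any base by Graber and Starr \cite{gs}. Qu \cite{qu1,qu2} treated smooth schemes which are finite over an abelian scheme. Litt \cite{litt} extended sections from ample divisors of dimension at least two and greater than that of the fibres, for smooth morphisms with nef relative cotangent bundle.

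\subsection{}
We deduce Theorem \ref{thm:main} from a statement of Noether--Lefschetz type, which bounds the size of the locus where new sections appear. Let $B$ now be smooth and projective of dimension $n\geq2$, let $\phi:B\to\P^M$ be a morphism which is birational onto its image, and put $H=\phi^*\cO(1)$. Let $U\subset B$ be a dense open set mapped isomorphically onto an open subset of $\phi(B)$. Denote by $Q_k$ the variety of $k$-dimensional subspaces of $H^0(B,dH)$ whose zero scheme $Y$ is smooth of codimension $k$ and meets $U$. We write $Y\in Q_k$, and we say ``over $Y$'' for ``over $Y\cap U$''.

\begin{thm}\label{thm:nl}
There is an integer $d_0$, depending only on $B$ and $\phi$, such that the following holds for $d\geq d_0$ and $1\leq k\leq n-1$. Let $\pi:X\to U$ be a proper morphism with fibres of dimension at most $r$. Consider those $Y\in Q_k$ over which there is a pseudosection not contained in any pseudosection over $B$. They lie in a countable union of closed subvarieties of $Q_k$, each of codimension greater than
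\[
2c_n\,d^nH^n-r .
\]
\end{thm}

\begin{cor}\label{cor:ab}
Suppose in addition that the fibres of $\pi$ contain no rational curves, as is the case for an abelian scheme. Then for $Y\in Q_k$ outside these subvarieties, every section over $Y\cap U$ extends to a section over $U$.
\end{cor}

Since $\dim Q_k\sim k\,d^nH^n/n!$, the codimension in Theorem \ref{thm:nl} has the largest possible order of magnitude. The same is true of the range of relative dimensions:

\begin{prop}\label{prop:sharp}
For $d\geq1$ and $1\leq k\leq n-1$ there is a projective morphism $X\to B$, with fibres of dimension less than $\dim Q_k$, which has a section over every member of $Q_k$ but has no pseudosection over $B$.
\end{prop}

Thus, for fixed $B$, the least degree $d$ for which complete intersection curves detect the pseudosections of all morphisms of relative dimension $r$ grows exactly like $r^{1/n}$, and these curves have genus $O(r)$. This determines, for complete intersections, the rate of growth asked for in \cite[Question 1.15]{qu1}. The dependence on $r$ is also discussed in \cite[\S7.3]{ghms}.

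\subsection{}
The proof is infinitesimal. It is closer to Green's proof of the explicit Noether--Lefschetz theorem \cite{green} and to the arguments of Ein and Voisin \cite{ein,voisin} than to the monodromy and degeneration arguments of \cite{fak,ghms,gs}. We reduce to a moving section over a divisor and, as in \cite{ghms}, to non-uniruled fibres. As in \cite{cp2}, the relative canonical bundle is then pseudo-effective. So the normal bundle of the section has at most the degree of the normal bundle of the divisor, and it has almost as many sections. The main step, Proposition \ref{prop:line}, shows that such a bundle has a line subbundle carrying nearly all of its degree. It follows that the deformations of the section through sufficiently many fixed points sweep out a multisection. The Hodge index theorem forces this multisection to have degree one.

\begin{rem}
The constant $c_n$ given by the proof is very small. For abelian schemes the curves of \cite{fak,gs} do not depend on the relative dimension, and we do not recover this; what is new in that case is the bound on the codimension. Note also that one cannot ask for a section over $Y$ to be \emph{equal} to the restriction of a pseudosection: a Severi--Brauer fibration without rational sections has sections over every smooth curve.
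\end{rem}

\subsection{Conventions}
We work over $\C$. Varieties are irreducible, except that $X$ is allowed to be reducible. A variety is called rationally connected if its smooth projective models are. The letter $K$, possibly decorated, denotes a countable algebraically closed subfield of $\C$. A complex point $t$ of a $K$-variety is \emph{$K$-generic} if it lies on no proper closed subvariety defined over $K$, and $K(t)$ is the field generated by its coordinates. A $K$-generic point lies in every dense open set defined over $K$, so generic smoothness applies to it. ``Generic over $K(t)$'' means generic over the algebraic closure of $K(t)$.

\section{Preliminary reductions}\label{sec:red}
\subsection{}
Until \S\ref{sec:end} we use the notation of Theorem \ref{thm:nl}, with $Q_0=\{B\}$. Put
\[
L=dH,\qquad e=d^{n-1}H^n,\qquad \ell=de=L^n,\qquad q=h^1(B,\cO_B).
\]
Note that $d\leq e$. The phrase ``for large $d$'' refers to a bound depending only on $B$, $\phi$ and the numerical parameters being held fixed. For $0<\ep<1$ put $\gamma(\ep)=\ep^n/(2\cdot n!)$. As $H$ is nef and big, $h^0(B,mH)\sim m^nH^n/n!$, so
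\begin{equation}\label{eq:vol}
h^0(B,\lfloor\ep d\rfloor H)\geq\gamma(\ep)\,\ell\qquad\text{for large }d.
\end{equation}
On a curve $C\in Q_{n-1}$ we write $\cO_C(1)=H|_C$. It has degree $e$, and $\cO_C(d)$ has degree $\ell$.

\begin{lem}\label{lem:koszul}
The members of $Q_k$, $k\leq n-1$, are connected. For $C\in Q_{n-1}$:
\begin{enumerate}
\item The map $H^0(B,mH)\to H^0(\cO_C(m))$ is injective if $m<d$. If $m=d$, its kernel has dimension $n-1$ and its cokernel has dimension at most $(n-1)q$.
\item For large $d$, the line bundle $\omega_C(-\lceil d/2\rceil)$ has a non-zero section.
\end{enumerate}
\end{lem}

\begin{proof}
By Kawamata--Viehweg vanishing, $H^i(B,-mH)=0$ for $m>0$ and $i<n$. Connectedness and (1) follow from this and the Koszul resolution of the ideal sheaf. For (2), choose $a\geq 0$ such that $(\phi_*\omega_B)(a)$ is globally generated. Since $C$ meets $U$, some section of $\omega_B(aH)$ is non-zero on $C$. By adjunction $\omega_C(a-(n-1)d)$ has a non-zero section, so it suffices to take $d\geq 2a$.
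\end{proof}

\subsection{}
Suppose that $B$, $\phi$, $U$ and $\pi$ are defined over $K$. For $Y\in Q_k$ put
\[
\df_K(Y)=\dim Q_k-\trdeg_K K(Y).
\]
This is the codimension of the smallest closed subvariety of $Q_k$ which is defined over $K$ and contains $Y$. There are only countably many subvarieties defined over $K$. So we must show that pseudosections over $Y$ extend whenever $\df_K(Y)+r\leq 2c_n\ell$.

Let $B_1\in Q_{k-1}$ be given by the subspace $I\subset H^0(B,L)$. The members of $Q_k$ given by subspaces containing $I$ are smooth divisors in $B_1$. They form an open subset $P^\circ$ of the projective space $P$ of lines in $H^0(B,L)/I$. If $I$ is defined over $K$ and $D\in P^\circ$, we put $\df_K(D/B_1)=\dim P-\trdeg_K K(D)$.

\begin{lem}\label{lem:flag}
For $Y\in Q_k$, $k\geq1$, there is a $B_1\in Q_{k-1}$ containing $Y$ such that
\[
\df_K(Y)=\df_K(B_1)+\df_{K_1}(Y/B_1),
\]
where $K_1$ is the algebraic closure of $K(B_1)$.
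\end{lem}

\begin{proof}
Let $Y$ be given by $J\subset H^0(B,L)$, and choose a hyperplane $I\subset J$ which is generic over $K(J)$. Its zero scheme $B_1$ is smooth of codimension $k-1$: this holds off $Y$ by Bertini's theorem, and along $Y$ because $Y$ is smooth of codimension $k$. The variety of flags $I\subset J$ has dimension $\dim Q_k+k-1=\dim Q_{k-1}+\dim P$. Computing $\trdeg_KK(I,J)$ in the two corresponding ways gives the formula.
\end{proof}

\subsection{}
Let $B_1$ be defined over $K$ and let $D\in P^\circ$. A \emph{moving section over $D$}, defined over $K$, consists of the following data:
\begin{itemize}
\item a smooth $K$-variety $T$, a non-constant $K$-morphism $T\to P^\circ$, and a $K$-generic point $t\in T(\C)$ mapping to $D$;
\item a smooth projective $K$-variety $V$ and a $K$-morphism $p:V\to B_1$;
\item a dominant rational map $\sigma:\mc D\dashrightarrow V$ over $B_1$, defined over $K$, where $\mc D\subset T\times B_1$ is the family of divisors parametrised by $T$.
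\end{itemize}
As the divisors move, $p$ is surjective. The map $\sigma$ restricts to a rational section of $p$ over $D=\mc D_t$, and we write $\sigma(D)$ for the closure of its image. The \emph{codimension} of the moving section is the codimension of the image of $T$ in $P$; it equals $\df_K(D/B_1)$. We call the moving section \emph{non-uniruled} if no component of the general fibre of $p$ is uniruled. Finite fibres are allowed.

\begin{lem}\label{lem:mrc}
Let $Z$ be a pseudosection of $\pi$ over $D\in P^\circ$, and suppose that $\df_K(D/B_1)<\dim P$. Then there is a non-uniruled moving section over $D$, defined over $K$ and with $\dim V\leq\dim B_1+r$, which has the following property. If $\sigma(D)$ lies in a subvariety $\Sigma\subset V$ mapping birationally onto $B_1$, then $Z$ lies in a pseudosection of $\pi$ over $B_1$.
\end{lem}

\begin{proof}
The pair $(D,Z)$ is defined over a finitely generated extension of $K$. Spreading out, we get $T\to P^\circ$ and $t$ as above, and a $K$-subvariety $\mc Z\subset T\times X$ with fibre $Z$ over $t$, such that $\mc Z\to\mc D$ is dominant with rationally connected general fibre. The map $T\to P^\circ$ is non-constant by our assumption on $D$. Let $W$ be the closure of the image of $\mc Z$ in $X$. It dominates $B_1$, and $\dim W\leq\dim B_1+r$. Since $t$ is $K$-generic, $Z$ meets every dense open subset of $W$ defined over $K$.

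Take a smooth projective model of $W$ over $B_1$, and form its relative maximal rationally connected fibration over the Stein factorisation \cite[IV.5]{kollar}. This gives a smooth projective $K$-variety $p:V\to B_1$ and a dominant rational map $\psi:W\dashrightarrow V$ over $B_1$ with rationally connected general fibre. By \cite[Corollary 1.4]{ghs}, no component of the general fibre of $p$ is uniruled.

The dominant map $\mc Z\dashrightarrow V$ contracts the general fibre of $\mc Z\to\mc D$. Otherwise there would be a rational curve in a fibre of $p$ through a $K$-generic point of $V$. Hence it factors through a dominant map $\sigma:\mc D\dashrightarrow V$ over $B_1$.

Choose dense open sets $W^\circ\subset W$ and $V^\circ\subset V$, defined over $K$, such that $\psi:W^\circ\to V^\circ$ is smooth and surjective with irreducible, rationally connected fibres. If $\Sigma$ is as in the statement, then the inverse image of $\Sigma\cap V^\circ$ in $W^\circ$ is irreducible and contains the dense subset $Z\cap W^\circ$ of $Z$. Its closure in $X$ is a pseudosection over $B_1$.
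\end{proof}

The absence of rational curves will be used only through the following known fact.

\begin{lem}\label{lem:psef}
Let $p:V\to B_1$ be a surjective morphism of smooth projective varieties, and suppose that no component of its general fibre is uniruled. Then $\omega_{V/B_1}$ is pseudo-effective.
\end{lem}

\begin{proof}
Let $V'\to B'$ be a morphism of smooth projective varieties which is a birational model of the connected part of the Stein factorisation of $p$, chosen so that $V'\to V$ and $B'\to B_1$ are morphisms. The general fibre of $V'\to B'$ has pseudo-effective canonical bundle by \cite{bdpp}. For a fibration with this property the relative canonical bundle is pseudo-effective; see \cite[Theorem 2.11]{cp1} and \cite[\S3]{cp2}. As $B'\to B_1$ is generically finite, $\omega_{B'/B_1}$ is effective. So $\omega_{V'/B_1}$ is pseudo-effective, and so is its push-forward $\omega_{V/B_1}$.
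\end{proof}

\section{Vector bundles on complete intersection curves}\label{sec:bundles}
\subsection{}
In this section $C$ is any member of $Q_{n-1}$ and $d$ is large. For a vector bundle $F$ on $C$ put
\[
\nu(F)=h^0(F)-h^0(F(-1)),\qquad \md F=\max\{\deg F' : F'\subset F\},
\]
where $F'$ runs over all subsheaves, including zero.

The map $\phi|_C$ is birational onto its image. So a general pencil of hyperplanes gives a morphism $f:C\to\P^1$ of degree $e$, with $f^*\cO(1)=\cO_C(1)$, whose monodromy group is the full symmetric group \cite[III.1]{acgh}. If $f_*F=\bigoplus\cO(a_i)$, then $\nu(F(j))$ is the number of $a_i\geq-j$. In particular it is non-decreasing in $j$.

The first lemma is a version of Castelnuovo's bound for bundles of any rank. For semistable bundles on plane curves, more precise bounds have been obtained by other methods in \cite{fl}.

\begin{lem}\label{lem:cast}
If the global sections of $F$ generate a subsheaf of rank $\rho$, then
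\[
\nu(F)\leq\rho+\frac{8}{d}\md F .
\]
\end{lem}

\begin{proof}
Let $E=\C(C)$ and $E_0=\C(\P^1)$. We first recall Castelnuovo's inequality: if $A,A'\subset E$ are non-zero $E_0$-subspaces, then
\begin{equation}\label{eq:cd}
\dim AA'\geq\min(e,\ \dim A+\dim A'-1).
\end{equation}
To see this, extend scalars to $\overline{E}_0$ and regard $A$ as a space of functions on the set of the $e$ embeddings of $E$. The Galois group acts on this set as the symmetric group, so the number of conditions imposed on $A$ by a subset depends only on its cardinality. Thus any $\dim A$ points impose independent conditions on $A$, and similarly for $A'$. Given at most $\dim A+\dim A'-1$ points, a product of two functions can then be made to vanish at all of them except any chosen one. This proves \eqref{eq:cd}.

Trivialise $\cO_{\P^1}(1)$ at the generic point, and let $W_j(F)$ be the $E_0$-span of $H^0(F(j))$ in the generic fibre of $F$. It has dimension $\nu(F(j))$. Replacing $F$ by the subsheaf generated by its sections does not change $W_0(F)$, so we may assume that $\rk F=\rho$. Put $A_j=W_j(\cO_C)$ and $a_j=\dim A_j$. Riemann--Roch for $F(j)$ and $\cO_C(j)$, $j\gg0$, gives
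\begin{equation}\label{eq:deg}
\deg F=h^0(F(-1))+\sum_{j\geq0}\bigl(\nu(F(j))-\rho a_j\bigr).
\end{equation}

Choose $\rho$ global sections which form a basis of the generic fibre of $F$, and filter this fibre by the corresponding flag of $E$-subspaces. The graded pieces of $W_0(F)$ are non-zero $E_0$-subspaces $U_1,\dots,U_\rho$ of $E$, and their dimensions $u_i\leq e$ add up to $\nu(F)$. Since $W_j(F)\supset A_jW_0(F)$, the graded pieces of $W_j(F)$ contain the spaces $A_jU_i$. By \eqref{eq:cd}, for $j\geq0$,
\[
\nu(F(j))-\rho a_j\geq\sum_{i=1}^\rho\min(e-a_j,\ u_i-1).
\]
The right side is non-negative, and it is at least $(\nu(F)-\rho)/2$ when $a_j\leq e/2$.

By Riemann--Roch and duality, $a_j+\nu(\omega_C(1-j))=e$. If $0\leq j\leq d/4$, then $\cO_C(j)$ embeds in $\omega_C(1-j)$ by Lemma \ref{lem:koszul}(2). In that case $a_j\leq\nu(\omega_C(1-j))$, so $a_j\leq e/2$. There are at least $d/4$ such $j$, and \eqref{eq:deg} gives $\deg F\geq d(\nu(F)-\rho)/8$.
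\end{proof}

\subsection{}
Let $\alpha:N\to\cO_C(d)$ be a map of vector bundles. We call the dimension of the cokernel of $H^0(N)\to H^0(\cO_C(d))$ the \emph{defect} of $\alpha$.

\begin{lem}\label{lem:p1}
If $\alpha$ has kernel $G$ and defect at most $s$, then for $j\geq0$ and $m\geq1$,
\[
h^0(N(-j))\geq h^0(\cO_C(d-j))-s-j\Bigl(\nu(G(m))+\frac sm\Bigr).
\]
\end{lem}

\begin{proof}
For a vector bundle $\mc E$ on $\P^1$, let $\mc E_i$ be the sum of the summands of degree at least $i$. This subbundle is functorial in $\mc E$. Put $\mc N=f_*N$ and $\mc L=f_*\cO_C(d)$, and let $\mc K$ and $\mc I$ be the kernel and image of $\mc N_0\to\mc L$.

We have $H^0(\mc N_0)=H^0(N)$ and $H^1(\mc N_0)=0$. So $H^1(\mc K)$ is the cokernel of $H^0(N)\to H^0(\mc I)$, and $h^1(\mc K)\leq s$. Each summand of $\mc K$ of degree less than $-m$ contributes at least $m$ to $h^1(\mc K)$, so there are at most $s/m$ of them. The other summands embed in $(f_*G)_{-m}$. Hence $\rk\mc K\leq\nu(G(m))+s/m$.

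For $i\geq0$ the kernel of $\mc N_i\to\mc L_i$ is contained in $\mc K$, so
\[
\nu(N(-i))\leq\nu(\cO_C(d-i))+\rk\mc K .
\]
Add these inequalities for $0\leq i<j$, and use $h^0(N)\geq h^0(\cO_C(d))-s$.
\end{proof}

\begin{lem}\label{lem:bounded}
Fix $0<\ep<1$ and an integer $b\geq1$, and write $\gamma=\gamma(\ep)$. Suppose that $\alpha:N\to\cO_C(d)$ has kernel $G$ and defect at most $s$, where
\[
\rk N\leq b,\qquad bs\leq\gamma^2\ell/256,\qquad \md G\leq\gamma\ell/32 .
\]
Then, for large $d$, $N$ has a line subbundle of degree at least $(1-\ep)\ell$.
\end{lem}

\begin{proof}
Take $j=d-\lfloor\ep d\rfloor$ and $m=\lceil\gamma d/(32b)\rceil$ in Lemma \ref{lem:p1}. By \eqref{eq:vol} and Lemma \ref{lem:koszul}(1), $h^0(\cO_C(d-j))\geq\gamma\ell$. We have
\[
\md G(m)\leq\md G+bme\leq\gamma\ell/16+be ,
\]
so Lemma \ref{lem:cast} gives
\[
j\,\nu(G(m))\leq bd+\gamma\ell/2+8be\leq\gamma\ell/2+9be .
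\]
Moreover $s+js/m\leq s+32bs/\gamma\leq\gamma\ell/4$. Therefore $h^0(N(-j))\geq\gamma\ell/4-9be$, which is positive when $d>36b/\gamma$. A non-zero section of $N(-j)$ gives a line subbundle of $N$ of degree at least $je\geq(1-\ep)\ell$.
\end{proof}

\subsection{}
We now allow the rank to be of the same order as $\ell$, and we remove the hypothesis on $G$.

\begin{prop}\label{prop:line}
For $0<\ep<1$ there is an $\eta=\eta(n,\ep)>0$ such that the following holds for large $d$. Let $C\in Q_{n-1}$, and let $\alpha:N\to\cO_C(d)$ be a map of vector bundles with defect $s$. If
\[
\md N\leq\ell\qquad\text{and}\qquad \rk N+s\leq\eta\ell ,
\]
then $N$ has a line subbundle of degree at least $(1-\ep)\ell$.
\end{prop}

\begin{proof}
Put
\[
\ep'=\frac{\gamma(\ep)}{32},\qquad \delta=\frac{\gamma(\ep')^2}{2560},\qquad b_0=\lceil\exp(1/\delta)\rceil,\qquad \eta=\frac{\delta}{2b_0}.
\]
Let $\mu_1\geq\mu_2\geq\cdots$ be the Harder--Narasimhan slopes of $N$, each repeated according to its rank, and put $\mu_i=0$ for $i>\rk N$. Let $b$ be the least positive integer with $\mu_b\leq\delta\ell/b$. If $b>1$ then $\mu_{b-1}>\mu_b$. So in all cases the Harder--Narasimhan filtration has a step $N_1$ of rank $b-1$. Since
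\[
\ell\geq\deg N_1\geq\delta\ell\sum_{i<b}\frac1i\geq\delta\ell\log b ,
\]
we have $b\leq b_0$.

We claim that $F=N/N_1$ has few sections. Its slopes are at most $\delta\ell/b$, so $H^0(F(-i))=0$ for $i>\delta d/b$. As $\deg N_1\geq0$, we have $\md F\leq\ell$, and Lemma \ref{lem:cast} gives $\nu(F)\leq\rk N+8e$. If the sections of $F(-1)$ generate a subsheaf of rank $\rho$, then $F$ has a subsheaf of degree at least $\rho e$, so $\rho\leq d\leq e$. Lemma \ref{lem:cast} now gives $\nu(F(-1))\leq9e$. Hence
\[
h^0(F)=\sum_{i\geq0}\nu(F(-i))\leq\rk N+8e+\frac{9\delta\ell}{b}.
\]
The defect $s_1$ of $\alpha|_{N_1}$ is at most $s+h^0(F)$. So if $d\geq16b_0/\delta$,
\begin{equation}\label{eq:s1}
bs_1\leq b_0\eta\ell+8b_0e+9\delta\ell\leq10\delta\ell=\frac{\gamma(\ep')^2\ell}{256}\leq\frac{\gamma(\ep)^2\ell}{256}.
\end{equation}

Let $G$ be the kernel of $\alpha|_{N_1}$, and let $G'\subset G$ be a subsheaf of degree $\md G$. It is saturated in $G$, hence in $N_1$, and $\md(G/G')=0$. By \eqref{eq:s1}, Lemma \ref{lem:bounded} applies to $N_1/G'\to\cO_C(d)$ with the parameter $\ep'$. It gives a line subbundle of $N_1/G'$ of degree at least $(1-\ep')\ell$. The inverse image of this subbundle in $N_1$ has degree at least $\md G+(1-\ep')\ell$, and at most $\ell$. Thus
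\[
\md G\leq\ep'\ell=\gamma(\ep)\ell/32 .
\]
So Lemma \ref{lem:bounded} applies to $N_1$ itself with the parameter $\ep$, and gives the required subbundle. Since $b\leq b_0$, the lower bound needed for $d$ is independent of $C$ and $N$.
\end{proof}

\section{Proof of the theorems}\label{sec:proof}
\subsection{}\label{sec:normal}
Consider a moving section $(T,t,V,\sigma)$ over $D\subset B_1$, defined over $K$ and of codimension $s$. Let $D^\circ$ be the set of $x\in D$ such that $\sigma$ is defined at $(t,x)$. Since $\mc D$ is smooth, $V$ is projective and $t$ is $K$-generic, $D-D^\circ$ has codimension at least two in $D$. On $D^\circ$ the section $\sigma$ is an immersion, with normal bundle $\mc N=\sigma^*T_V/T_D$. There is a linear map
\[
\theta:T_tT\to H^0(D^\circ,\mc N).
\]
To compute $\theta(v)$ at $x$, one lifts $v$ to a tangent vector to $\mc D$ at $(t,x)$ and applies $d\sigma$. If $T'\subset T$ is a smooth subvariety through $t$, then the differential of $\sigma$ restricted to $\mc D\times_TT'$ has rank
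\begin{equation}\label{eq:rank}
\dim D+\dim\{\theta(v)(x):v\in T_tT'\}
\end{equation}
at the point $(t,x)$.

Let $C\subset D$ be cut out by $\dim D-1$ sections of $L$ which are generic over $K(t)$; thus $C=D$ if $D$ is a curve. Then $C\in Q_{n-1}$ and $C\subset D^\circ$, and $C$ contains points of $D$ which are generic over $K(t)$. Put $N=\mc N|_C$. The differential of $p$ induces a map
\[
\alpha:N\to N_{D/B_1}|_C\cong\cO_C(d).
\]

\begin{lem}\label{lem:normal}
\begin{enumerate}
\item $N$ has rank $\dim V-\dim B_1+1$ and is generically generated by its global sections.
\item The defect of $\alpha$ is at most $s+(n-1)q$.
\item If the moving section is non-uniruled, then $\md N=\deg N\leq\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) follows from \eqref{eq:rank} with $T'=T$, because $\sigma$ is dominant.

Let $J\subset H^0(B,L)$ be the subspace defining $D$. Up to a non-zero scalar, the map $v\mapsto\alpha(\theta(v)|_C)$ is the composite
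\[
T_tT\to T_DP\cong H^0(B,L)/J\to H^0(\cO_C(d)).
\]
The first map has cokernel of dimension $s$ by generic smoothness. So (2) follows from Lemma \ref{lem:koszul}(1).

By (1), every quotient of $N$ has non-negative degree, so $\md N=\deg N$. Adjunction gives
\[
\deg N=\ell-\deg(\sigma^*\omega_{V/B_1}|_C).
\]
The curve $\sigma(C)$ passes through a $K$-generic point of $V$, so it lies in no effective divisor defined over $K$. Every big line bundle defined over $K$ therefore has non-negative degree on it. By passing to the limit, the same holds for $\omega_{V/B_1}$, which is pseudo-effective by Lemma \ref{lem:psef}. This proves (3).
\end{proof}

\subsection{}
We now fix the constants:
\[
\ep=\frac{\gamma(1/3)}{7},\qquad 2c_n=\min\Bigl(\ep,\ \frac{\eta(n,\ep)}{2}\Bigr).
\]
Since $h^0(B,L)\sim\ell/n!$, for large $d$ we have
\begin{equation}\label{eq:room}
\dim P\geq h^0(B,L)-(n-1)\geq7\ep\ell .
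\end{equation}

\begin{prop}\label{prop:key}
Let $d$ be large. Let $(T,t,V,\sigma)$ be a non-uniruled moving section over $D\subset B_1$, of codimension $s$ and with $\dim V\leq\dim B_1+r$. If $r+s\leq2c_n\ell$, then $\sigma(D)$ lies in a subvariety of $V$ which maps birationally onto $B_1$.
\end{prop}

\begin{proof}
Let $C$, $N$ and $\alpha$ be as in \S\ref{sec:normal}. For large $d$ we have $r+1+s+(n-1)q\leq\eta\ell$. By Lemma \ref{lem:normal} and Proposition \ref{prop:line}, there is a line subbundle $\Lambda\subset N$ of degree at least $(1-\ep)\ell$. The quotient $N/\Lambda$ is generically generated by its sections, and has rank at most $r$ and degree at most $\ep\ell$. It therefore contains a trivial bundle with colength at most $\ep\ell$. As $r\leq\ep\ell$, we get
\begin{equation}\label{eq:h}
h^0(N/\Lambda)\leq h:=\lfloor2\ep\ell\rfloor .
\end{equation}

\emph{Step 1: choice of points.}
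Choose $(x_0,x_1,\dots,x_h)\in C^{h+1}$ generic over a countable field which contains $K(t)$ and over which $\Lambda$ and the equations of $C$ are defined. We claim that this point of $D^{h+1}$ is generic over $K(t)$.

Consider the variety parametrising $\dim D-1$ sections of $L$ which cut out a smooth curve in $D$, together with $h+1$ points on that curve. It is irreducible, and our choices form a point of it which is generic over $K(t)$. So it suffices to show that its projection to $D^{h+1}$ has surjective differential at this point. The points $x_i$ can be moved freely along $C$. By \eqref{eq:room} and Lemma \ref{lem:koszul}(1), they impose independent conditions on $H^0(B,L)$. So by varying the equations we can also move them independently in all directions of $N_{C/D}\cong\cO_C(d)^{\oplus(\dim D-1)}$. This proves the claim.

\emph{Step 2: a multisection containing $\sigma(D)$.}
By Step 1, $\xi=(t,x_1,\dots,x_h)$ is a $K$-generic point of the $h$-fold fibre product of $\mc D$ over $T$. The map $\sigma$ induces a rational map from this fibre product to $V^h$. Let $K'$ be the algebraic closure of the field generated over $K$ by the image of $\xi$, and let $T'$ be the component through $\xi$ of the smooth locus of the fibre. It is a $K'$-variety, and $\xi$ is a $K'$-generic point of it.

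Since $\sigma$ is a map over $B_1$, the points $x_1,\dots,x_h$ are constant along $T'$. So we may regard $T'$ as a subvariety of $T$ through $t$. By generic smoothness,
\[
T_tT'=\{v\in T_tT:\theta(v)(x_1)=\dots=\theta(v)(x_h)=0\}.
\]
Let $S\subset T_tT$ be the subspace of those $v$ for which $\theta(v)|_C$ is a section of $\Lambda$. By \eqref{eq:h}, $S$ has codimension at most $h$, and a section of $N/\Lambda$ vanishing at the generic points $x_1,\dots,x_h$ is zero. Hence $T_tT'\subset S$. As $\Lambda$ has rank one, $T_tT'$ is cut out in $S$ by $h$ linear conditions. So $T_tT'$ has codimension at most $2h$ in $T_tT$. The image of $T'$ in $P$ therefore has codimension
\[
s'\leq s+2h\leq5\ep\ell .
\]
By \eqref{eq:room}, $T'\to P$ is non-constant, so $\mc D'=\mc D\times_TT'$ dominates $B_1$.

By Step 1, $(t,x_0)$ is a $K'$-generic point of $\mc D'$. Since $T_tT'\subset S$, formula \eqref{eq:rank} shows that $\sigma|_{\mc D'}$ has rank at most $\dim D+1=\dim B_1$ at this point. So the closure $\Sigma$ of $\sigma(\mc D')$ is a $K'$-subvariety of $V$ which contains $\sigma(D)$, and the map $\Sigma\to B_1$ is surjective and generically finite.

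\emph{Step 3: the degree of $\Sigma$.}
Let $\wt\Sigma$ be a projective resolution of $\Sigma$ over $K'$, and let $g:\wt\Sigma\to B_1$ be the induced map. The map $\sigma$ lifts to $\sigma':\mc D'\dashrightarrow\wt\Sigma$. Then $(T',t,\wt\Sigma,\sigma')$ is a moving section over $D$, defined over $K'$ and of codimension $s'$. Apply \S\ref{sec:normal} to it, using a new curve $C'\subset D$ which is generic over $K'(t)$. We obtain a line bundle $N'$ and a map $N'\to\cO_{C'}(d)$ of defect at most $s'+(n-1)q\leq6\ep\ell$, for large $d$.

This map is non-zero by \eqref{eq:room}, so $N'=\cO_{C'}(d)(-R)$ for an effective divisor $R$. The divisor $R$ imposes at most $6\ep\ell$ conditions on $H^0(\cO_{C'}(d))$. Let $m=\lfloor d/3\rfloor$. Multiplying by a section of $\cO_{C'}(d-m)$ which vanishes at no point of $R$, we see that $R$ also imposes at most $6\ep\ell$ conditions on $H^0(\cO_{C'}(m))$. The latter space has dimension at least $\gamma(1/3)\ell=7\ep\ell$, by \eqref{eq:vol} and Lemma \ref{lem:koszul}(1). So one of its non-zero elements vanishes on $R$. Hence $\deg R\leq me\leq\ell/3$, and
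\[
\deg N'\geq2\ell/3 .
\]

Put $D'=\sigma'(D)$, $L'=g^*L$ and $n_1=\dim B_1$. The morphism $D'\to D$ is birational and $D$ is smooth. So it is an isomorphism away from a closed subset of $D$ of codimension at least two, and $C'$ avoids this subset. The $n_1-2$ equations of $C'$ therefore cut out on $D'$ exactly the curve $\sigma'(C')$, along which $D'$ is smooth with normal bundle $N'$. Thus
\[
D'^2\cdot L'^{\,n_1-2}=\deg N',\qquad D'\cdot L'^{\,n_1-1}=\ell,\qquad L'^{\,n_1}=\ell\deg g .
\]
The line bundle $L'$ is big and globally generated. The Hodge index theorem, on a surface cut out by $n_1-2$ general members of $|L'|$, gives
\[
\ell^2\geq\deg N'\cdot\ell\deg g\geq\tfrac23\,\ell^2\deg g .
\]
So $\deg g=1$, and $\Sigma$ maps birationally onto $B_1$.
\end{proof}

\subsection{}\label{sec:end}
The results stated in the introduction now follow.

\begin{proof}[Proof of Theorem \ref{thm:nl}]
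Let $d$ be large, and choose $K$ over which $B$, $\phi$, $U$ and $\pi$ are defined. We show by induction on $k$ that if $Y\in Q_k$ and $\df_K(Y)+r\leq2c_n\ell$, then every pseudosection $Z$ over $Y$ lies in a pseudosection over $B$. There is nothing to prove for $k=0$.

For $k\geq1$, choose $B_1$ and $K_1$ as in Lemma \ref{lem:flag}. Both $\df_K(B_1)$ and $s=\df_{K_1}(Y/B_1)$ are at most $\df_K(Y)$. In particular $s<\dim P$, by \eqref{eq:room}. Lemma \ref{lem:mrc} and Proposition \ref{prop:key}, applied over $K_1$, show that $Z$ lies in a pseudosection over $B_1$. By induction, this lies in a pseudosection over $B$.

It follows that each $Y$ for which the conclusion fails lies in a subvariety of $Q_k$ which is defined over $K$ and has codimension greater than $2c_n\ell-r$. There are countably many such subvarieties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\phi:\wt B\to\P^M$ be a projective resolution of the closure of $B$, so that $H^n=\deg B$. Let $U$ be a smooth dense open subset of $B$ over which $\phi$ is an isomorphism and the fibres of $\pi$ have dimension at most $r=\lfloor c_n\ell\rfloor$. We apply Theorem \ref{thm:nl} to $\wt B$ and $\pi^{-1}(U)\to U$.

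Both $h^0(\wt B,dH)$ and the Hilbert function of the closure of $B$ are equal to $\ell/n!+O(d^{n-1})$. So the forms of degree $d$ on $\P^M$ give a subspace of $H^0(\wt B,dH)$ of codimension $O(d^{n-1})$. By Bertini's theorem, the complete intersections of such forms give a non-empty irreducible subvariety $Q'\subset Q_k$, also of codimension $O(d^{n-1})$. For large $d$ this codimension is less than $c_n\ell\leq2c_n\ell-r$. Hence $Q'$ is contained in none of the subvarieties of Theorem \ref{thm:nl}, and a very general point of $Q'$ avoids all of them. The corresponding $Y\subset B$ is irreducible and meets $U$, so the result follows by taking closures in $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ab}]
As the fibres contain no rational curves, a pseudosection over $B$ is the closure of the image of a rational section. The indeterminacy of this rational section can be resolved by blowing up smooth centres in the smooth variety $U$. The fibres of such a modification are connected by chains of rational curves, so they map to points of $X$. Thus the rational section is a section over $U$. A section over $Y\cap U$ contained in its image is its restriction.
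\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $\Gr$ be the Grassmannian containing $Q_k$, and let $w$ be its dimension. Choose an elliptic curve $A$ which is not an isogeny factor of the Albanese variety of $B$, and choose finite surjective morphisms $\Gr\to\P^w$ and $A^w\to\P^w$. Let $T$ be the reduced fibre product. It is finite and surjective over both $\Gr$ and $A^w$. Hence $T$ contains no rational curves, and every rational map from $B$ to $T$ is constant.

For $t\in T$, let $Y_t\subset B$ be the zero locus of the corresponding subspace of $H^0(B,dH)$, and put
\[
X=\{(b,t)\in B\times T: b\in Y_t\}.
\]
The fibres of $X\to B$ have dimension $w-k$, and $b\mapsto(b,t)$ is a section over $Y_t$. A pseudosection over $B$ would be the graph of a rational map $B\dashrightarrow T$. This map would have a constant value $t$, and we would have $B=Y_t$, which is impossible.
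\end{proof}

\end{document}
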